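\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\FN}{F_N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\def\phi{\varphi}
\def\epsilon{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Dehn twists and coarse superrigidity]{Dehn twists and coarse superrigidity for automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a subgroup of $\Aut(\FN)$, $N\geq 3$, which contains the inner automorphisms and some power of every Nielsen twist. We show that every coarse embedding of $\Gamma$ into $\Aut(\FN)$ is at bounded distance from a left translation. The embedding may be distorted and need not be coarsely onto, and $\Gamma$ may have infinite index and need not be finitely generated. In particular $\Aut(\FN)$ does not embed coarsely into any of its subgroups of infinite index.

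The proof studies the flats spanned by commuting Dehn twists, through an isoperimetric argument for top-dimensional cycles, and it recovers subgroups of $\FN$ from limit points in the boundary of Outer space.
\end{abstract}

\maketitle

\section{Introduction}

Dehn twists are the simplest automorphisms of infinite order of a free group $\FN$, and they are remarkably easy to recognise. Cohen and Lustig \cite{CL} showed that the splitting underlying a Dehn twist can be read off from the limits of its orbits in Outer space, and Lustig and Ye \cite{LY} extended this to automorphisms of quadratic growth. Commuting twists are also behind the algebraic rigidity theorems for $\Out(\FN)$ and $\Aut(\FN)$: commensurations are conjugations, by work of Farb--Handel \cite{FH}, Horbez--Wade \cite{HW} and Bridson--Wade \cite{BW}, and this remains true for many subgroups of infinite index that contain enough twists. Guirardel and Horbez \cite{GH} proved a measurable version for $\Out(\FN)$.

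For mapping class groups there is a parallel metric theory. Their quasi-isometries are close to translations, by Mosher--Whyte \cite{Mo} for once-punctured surfaces and by Hamenst\"adt \cite{Ham} and Behrstock--Kleiner--Minsky--Mosher \cite{BKMM} in general. The strongest statement of this kind that we know is due to Bowditch \cite{Bo}, who allows quasi-isometric embeddings. The general results rest on the Masur--Minsky theory, which is not available for free groups. The proof of Mosher and Whyte uses that the fibre of the Birman sequence is a manifold, and it is pointed out in \cite{Mo} that it fails for $\Aut(\FN)$ for this reason.

\smallskip

In this paper we show that Dehn twists can be recognised from much less than a quasi-isometry. A map $f$ between metric spaces is a {\em coarse embedding} if
$$\rho_-(d(x,y))\ \leq\ d(f(x),f(y))\ \leq\ \rho_+(d(x,y))$$
for some non-decreasing {\em control functions} $\rho_\pm$ which tend to infinity. A countable group carries a proper left-invariant metric, unique up to coarse equivalence, and every injective homomorphism is a coarse embedding.

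A {\em Nielsen twist} is an automorphism which, for some basis of $\FN$ and two of its elements $x\neq a$, maps $x$ to $ax$ and fixes the other basis elements. We call $\Gamma\leq\Aut(\FN)$ {\em twist-full} if it contains $\Inn(\FN)$ and a positive power of every Nielsen twist. The powers may depend on the twist.

\begin{thm}\label{main}
Let $N\geq 3$ and let $\Gamma\leq \Aut(\FN)$ be twist-full. For every coarse embedding $f:\Gamma\to\Aut(\FN)$ there is a unique $g\in\Aut(\FN)$ such that
$$\sup_{x\in\Gamma} d(f(x),gx)<\infty .$$
The supremum is bounded in terms of $\Gamma$ and the control functions of $f$.
\end{thm}

Quasi-isometries of the whole group are a special case. The point of the theorem is that three hypotheses of that case can be dropped at once: surjectivity, linear control, and cocompactness of the source. Each of the following consequences needs at least one of these extensions.

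\begin{cor}\label{maincor}
Let $N\geq 3$ and let $\Gamma\leq\Aut(\FN)$ be twist-full.

\smallskip\noindent
(1) $\Gamma$ embeds coarsely into a subgroup $\Gamma'\leq\Aut(\FN)$ if and only if a finite index subgroup of $\Gamma$ is conjugate into $\Gamma'$.

\smallskip\noindent
(2) Every injective homomorphism $\Gamma\to\Aut(\FN)$ is a conjugation.

\smallskip\noindent
(3) If $\Lambda$ is a countable group, and each of $\Lambda$ and $\Aut(\FN)$ embeds coarsely into the other, then there is a homomorphism $\Lambda\to\Aut(\FN)$ with finite kernel and image of finite index.
\end{cor}

For example, the kernel $\Gamma_q$ of the map from $\Aut(\FN)$ to the outer automorphism group of the free Burnside group of exponent $q$ is twist-full. It has infinite index for large odd $q$ \cite{Co}. If $q'$ is prime to $q$, then $\Gamma_q\Gamma_{q'}$ contains all Nielsen twists and so has index at most two. Hence, for large primes $q$, none of the groups $\Gamma_q$ embeds coarsely into another one.

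\smallskip

The group $\Aut(\FN)$ is a bundle of trees over $\Out(\FN)$, and commuting twists span flats of top dimension in it. Following Whyte's idea \cite{Mo}, we view these flats as cycles. An adaptation of the monotonicity argument for minimal surfaces shows that the image of a flat meets the fibres in lines with only finitely many ends, however distorted it is (section \ref{sec-ends}). Where a flat branches along a hyperplane, its image branches either in the fibres or in the base (section \ref{sec-vert}). In the first case the branching is carried by a subgroup of $\FN$, which we find, as in \cite{CL,LY}, from a limit tree (section \ref{sec-rigid}). This cannot happen for two commuting branchings (section \ref{sec-cross}), and so $f$ maps fibres into fibres (section \ref{sec-fibres}). As in the work of Farb and Mosher \cite{FM} on surface groups, it then remains to study a map of $\partial \FN$. Here this map is a priori only an embedding (section \ref{sec-boundary}).

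\section{Preliminaries}

Throughout, $F=\FN$ with $N\geq 3$, $G=\Aut(F)$ and $d=2N-3$. We identify $F$ with $\Inn(F)$ through $w\mapsto \ad(w)$. A constant is {\em uniform} if it depends only on control functions and on data that have been fixed. We write $C$ for such constants, and $x\approx y$ for points at uniformly bounded distance.

\subsection{Top cycles}

All chains are cellular and locally finite, with coefficients in $\Z/2$. We write $|c|$ for the support of $c$, and $\#c$ for its number of cells. A {\em top cycle} is a cycle whose dimension is that of the complex.

Let $X$ and $Y$ be uniformly contractible complexes of bounded geometry. A coarsely Lipschitz map $\phi$ from a subcomplex of $Y$ to $X$ is approximated by a chain map $\phi_\#$, which sends each cell to a chain uniformly close to its image. Approximations of close maps are chain homotopic, through a homotopy with the same property. Homologous top cycles are equal. Applying these facts to $\phi$ and to a coarse inverse, defined near its image, gives the following standard lemma (compare \cite{Mo}, section 2).

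\begin{lem}\label{cycles}
Let $\dim X=\dim Y$ and let $\phi:Y\to X$ be a coarse embedding. Then $\phi$ induces an injective linear map $\phi_*$ on top cycles, and $|\phi_*c|$ is uniformly Hausdorff close to $\phi(|c|)$. Every top cycle supported in a bounded neighbourhood of $\phi(Y)$ is in the image of $\phi_*$. \qed
\end{lem}

A Euclidean space has exactly one non-zero top cycle, and a half-space has none.

\subsection{The tree bundle}

Let $K$ be the spine of Outer space \cite{CV}. It is contractible, of dimension $d$, and $\Out(F)$ acts on it properly and cocompactly. A simplex $\sigma$ is a chain of collapses of free simplicial $F$-trees. Let $T_\sigma$ be the largest tree of the chain, with edges of length one. Gluing the spaces $\sigma\times T_\sigma$ along the collapse maps gives a contractible $(d+1)$-dimensional complex $E$, with a proper cocompact $G$-action and a projection $p:E\to K$. We regard $T_\sigma$ as the fibre over the barycentre of $\sigma$. The group $F$ acts trivially on $K$, and in the usual way on each fibre.

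Fix a basis of $F$, let $T_{\sigma_0}$ be its Cayley tree, and let $o\in T_{\sigma_0}$ be the vertex $1$. We identify $g\in G$ with $go\in E$. The fibre through $go$ is the Cayley tree of the image of the basis under $g$, and its vertices form the coset $gF$.

Every fibre has boundary $\partial F$. The collapse maps move points by a bounded amount, and they respect the line $(\xi,\xi')$ between two ends and the median $m_\sigma(\xi,\xi',\xi'')$ of three ends. Hence $\sigma\mapsto m_\sigma(\xi,\xi',\xi'')$ is a coarsely Lipschitz section, and lines with the same ends in nearby fibres are uniformly close. Distances in a fibre and in $E$ are uniformly coarsely equivalent. Two rays in fibres are at finite Hausdorff distance if and only if they have the same end.

If $\dim\sigma=d$, then $T_\sigma$ is trivalent. So a top cycle $c$ of $E$ consists, over each $d$-simplex $\sigma$, of disjoint lines in $T_\sigma$. We call the ends of all these lines the {\em ends of $c$}. If they are finite in number, we write
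$$c=\sum_\xi z_\xi\otimes \xi ,$$
where $z_\xi$ is the sum of those $\sigma$ over which $\xi$ occurs. The condition $\partial c=0$ says that each $z_\xi$ is a top cycle of $K$, and $\sum z_\xi=0$. For any top cycle $z$ of $K$, the lines $(\xi,\xi')$ over $z$ form a top cycle $z\otimes(\xi,\xi')=z\otimes\xi+z\otimes\xi'$. If $U\subset\partial F$ is clopen, then the coefficient of $\sigma$ in $\sum_{\xi\in U}z_\xi$ is the sum of a fixed finite set of coefficients of $c$.

\subsection{Subgroups of free groups}

For a finitely generated $A\leq F$ we write $\partial A\subset \partial F$ for its limit set, and $C(A)\leq G$ for its pointwise stabiliser. Recall that $A\cap B$ is finitely generated if $A$ and $B$ are, that $\partial(A\cap B)=\partial A\cap\partial B$, and that $A$ is not conjugate to a proper subgroup of itself. We also use the following results.

\begin{itemize}
\item[(F1)] Ascending chains of subgroups of bounded rank stabilise. A finitely generated subgroup $A$ has only finitely many overgroups in which it is not contained in a proper free factor \cite{Ta}.
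\item[(F2)] The subgroup fixed by any set of automorphisms of $F$ has rank at most $N$ \cite{DV}.
\item[(F3)] Let $\psi$ be atoroidal and fully irreducible, let $1\neq w\in F$, and let $J$ be finitely generated of infinite index. If $|m|$ is large, no non-trivial power of $\psi^m(w)$ is conjugate into $J$. Indeed these classes converge to a lamination of $\psi^{\pm1}$, which $J$ does not carry (\cite{BFH}, Proposition 2.4).
\item[(F4)] If $A$ is finitely generated and non-abelian, then $C(A)$ embeds in $\Out(F)$ and has a finite index subgroup with a finite classifying space \cite{GL2}.
\item[(F5)] Write $\dim$ for virtual cohomological dimension over $\Z/2$, so that $\dim \Out(F_k)=2k-3$ and $\dim\Aut(F_k)=2k-2$ \cite{CV}. For virtually torsion-free groups of finite dimension, $\dim$ is subadditive in extensions. It is additive if the kernel is virtually of type FP (Fel'dman; see \cite{Bi}, Theorem 5.5).
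\end{itemize}

The {\em displacement} of $w\in F$ at a point $x\in T_\sigma$ is the distance from $x$ to $wx$ in $T_\sigma$. We say that $A$ is {\em bounded} on a set $Z\subset E$ if each of its elements has bounded displacement on $Z$.

\begin{lem}\label{bounded}
Let $A$ be finitely generated and non-abelian. It is bounded on $Z$ if and only if $Z$ lies in a bounded neighbourhood of $C(A)o$. In this case $Z$ meets the fibres in sets of bounded diameter, and the orbit maps $A\to T_\sigma$, $w\mapsto wx$, for $x\in Z$, are uniform quasi-isometric embeddings.
\end{lem}

\begin{proof}
The displacement of $w$ at $go$ is the length of $g^{-1}(w)$. So $A$ is bounded on a set of points $go$ if and only if the $g^{-1}$ have finitely many restrictions to $A$. This gives the first and the last claim. The second holds since the axes of two non-commuting elements overlap by at most the sum of their translation lengths.
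\end{proof}

\section{Ends of flats}\label{sec-ends}

\begin{prop}\label{finite}
Let $\phi:\R^{d+1}\to E$ be a coarse embedding. Then $c=\phi_*[\R^{d+1}]$ has finitely many ends, and their number is uniformly bounded.
\end{prop}

\begin{proof}
We first note that every finite $(d+1)$-chain $b$ supported in $|c|$ satisfies
\begin{equation}\label{isop}
\#b\leq C(\#\partial b)^{(d+1)/d}.
\end{equation}
Indeed, let $\psi$ be a coarse inverse of $\phi$. The inequality holds for $\psi_\#b$ in $\R^{d+1}$, and $b$ differs from $\phi_\#\psi_\#b$ by the image of $\partial b$ under the chain homotopy.

Let $U\subset \partial F$ be a clopen set which contains an end of $c$. Call an edge of a fibre {\em pure} if all ends on one of its two sides lie in $U$. Let $c_U\neq 0$ be the part of $c$ formed by the cells $\sigma\times e$ with $e$ pure. Collapse maps preserve the partition of $\partial F$ defined by a surviving edge. Hence $\partial c_U$ consists only of cells $\sigma\times v$, where $v$ is a vertex at which a line of $c$ passes from an impure edge to a pure one. From $v$ onwards this line is pure. So each cell of $\partial c_U$ is the start of a ray in $c_U$, and these rays have no common edges.

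To each cell of $c$ assign the norm $r$ of a point of $\R^{d+1}$ which is mapped close to it. Let $b_R$ be the part of $c_U$ with $r\leq R$, and put $V(R)=\#b_R$. A cell of $\partial b_R$ either is a face of a cell of $c_U$ with $|r-R|\leq C$, or starts one of the above rays, which then contains such a cell. So (\ref{isop}) gives
$$V(R)^{d/(d+1)}\leq C\,\big(V(R+C)-V(R-C)\big).$$
Once $V$ is positive, $V^{1/(d+1)}$ therefore grows by a uniform amount on each interval of length $2C$. Thus $\liminf V(R)/R^{d+1}\geq\epsilon$ for a uniform $\epsilon>0$.

On the other hand, $c$ has at most $CR^{d+1}$ cells with $r\leq R$, for $R\geq1$. If the sets $U_i$ are disjoint, each cell belongs to at most two of the $c_{U_i}$. Hence at most $2C/\epsilon$ disjoint clopen sets can contain an end of $c$.
\end{proof}

From now on we consider coarse embeddings $\phi:Y\to E$, where $Y$ is the product of one or two $4$-valent trees with a Euclidean space, of total dimension $d+1$. We view $Y$ as the Cayley complex of $F_2\times\Z^d$ or $F_2\times F_2\times\Z^{d-1}$, and call the elements of this group {\em translations}. A {\em flat} is obtained by choosing a line in each tree. Its {\em cycle} is the image of its fundamental cycle under $\phi_*$.

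A point of $E$ near $\phi(Y)$ has {\em coordinates} in $Y$, defined up to bounded error. An end $\xi\in\partial F$ is {\em tangent} to $Z\subset Y$ if a ray to $\xi$ in some fibre stays in a bounded neighbourhood of $\phi(Z)$. The {\em coordinates of $\xi$} are those of the points of such a ray.

\begin{lem}\label{tangent}
(1) The ends tangent to a flat are exactly the ends of its cycle. At most two ends are tangent to a line of $Y$.

\smallskip\noindent
(2) Along an end of the cycle of a flat, each tree coordinate is bounded or converges to an end of that tree.
\end{lem}

\begin{proof}
(1) A ray in $T_\sigma$ that stays near the support of the cycle stays near its lines over finitely many simplices. Hence it stays near finitely many lines of $T_\sigma$ whose ends are ends of the cycle. The converse is clear. A ray that stays near the image of a line is at finite Hausdorff distance from the image of one of its two halves.

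(2) Let $(\eta^-,\eta)$ be the line in the tree in question. Let $\rho$ be a ray in the cycle whose coordinate is unbounded in the direction of $\eta$. For a vertex $x$ of the line, let $\eta'$ branch off at $x$, and let $c'$ be the cycle obtained by using $(\eta',\eta)$ instead of $(\eta^-,\eta)$. The two cycles agree far beyond $x$, since their sum is the cycle given by $(\eta^-,\eta')$. So $c'$ contains infinitely many edges of $\rho$, and by Proposition \ref{finite} it contains a subray. Hence the coordinate of $\rho$ eventually stays near $[x,\eta)$.
\end{proof}

\begin{defn}
Given translations $s_m$, choose $g_m\in G$ such that the maps $g_m\phi s_m$ send the base point to a bounded set. Their pointwise limit along an ultrafilter is a {\em limit} of $\phi$. It is a limit {\em along} a subgroup if all $s_m$ belong to that subgroup.
\end{defn}

A limit has the same control functions as $\phi$. With a fixed normalisation the limits along a subgroup form a compact set, which contains the limits of its members. Taking the limit of the chain maps too, we see that the cycles of flats converge cell by cell. So each end of a limit cycle is the limit of the $g_m$-images of ends of the approximating cycles. Limit cycles are non-zero, by Lemma \ref{cycles}.

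\section{Vertical and horizontal branching}\label{sec-vert}

Let $\phi:T\times H\to E$ be a coarse embedding, with $T$ a tree and $H=\R^d$. Put $H_x=\{x\}\times H$. For distinct $\eta,\eta'\in\partial T$ let $c(\eta,\eta')$ be the cycle of the flat $(\eta,\eta')\times H$. It depends continuously on $\eta$ and $\eta'$, and $c(\eta,\eta')+c(\eta',\eta'')=c(\eta,\eta'')$.

\begin{defn}
We say that $T\times H$ is {\em vertical} if there are a top cycle $z$ of $K$, called the {\em base}, and a map $\xi:\partial T\to\partial F$ such that
$$c(\eta,\eta')=z\otimes(\xi(\eta),\xi(\eta'))\qquad\text{for all }\eta\neq\eta'.$$
It is {\em horizontal} if all $c(\eta,\eta')$ have the same two ends.
\end{defn}

Since the cycles are non-zero, $\xi$ is injective, and both properties pass to limits. In the horizontal case the two ends are tangent to all flats, and hence to $H_x$.

\begin{lem}\label{vertical}
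Suppose that $T\times H$ is vertical.

\smallskip\noindent
(1) On each $H_x$ the map $p\phi$ is a uniform coarse embedding, with image uniformly Hausdorff close to $|z|$.

\smallskip\noindent
(2) For every simplex $\sigma$ of $z$ there is a uniform quasi-isometric embedding $\iota_\sigma:T\to T_\sigma$ with boundary map $\xi$. The set of all $\iota_\sigma(x)$ is uniformly Hausdorff close to $\phi(H_x)$.
\end{lem}

\begin{proof}
Choose $\eta_1,\eta_2,\eta_3$ with median $x$, and let $\iota_\sigma(x)$ be the median of the $\xi(\eta_i)$ in $T_\sigma$. It lies on all three cycles $c(\eta_i,\eta_j)$, so $\iota_\sigma(x)\approx\phi(x,s(\sigma))$ for a map $s:|z|\to H$. This map is coarsely Lipschitz, and $p\phi(x,s(\sigma))\approx\sigma$. Hence $s$ is proper, and $p\phi$ pushes the top cycle $s_\#z$ back to $z\neq0$. It follows that $s_\#z=[H]$, so $s$ is uniformly coarsely onto. This proves (1) and the last claim of (2).

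By (1), a fibre meets a bounded neighbourhood of $\phi(H_x)$ in a uniformly bounded set. So $\iota_\sigma(x)$ is coarsely independent of the $\eta_i$, and $\iota_\sigma$ is coarsely Lipschitz. It is a coarse embedding because $\phi$ is, and a coarse embedding between trees is a quasi-isometric embedding. It maps each line $(\eta,\eta')$ close to the line $(\xi(\eta),\xi(\eta'))$, so its boundary map is $\xi$.
\end{proof}

\begin{prop}\label{regular}
Every coarse embedding $\phi:T\times H\to E$ has a limit along $H$ which is vertical or horizontal.
\end{prop}

\begin{proof}
Fix three ends $\eta_1,\eta_2,\eta_3$ with median $x$. Put $\Pi_i=[x,\eta_i)\times H$ and $c_{ij}=c(\eta_i,\eta_j)$, and let $\Xi$ be the set of ends of the three cycles $c_{ij}$. Replace $\phi$ by a limit along $H$ for which $\Xi$ has the least number of elements. We claim that one of the following holds:
\begin{itemize}
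\item[(i)] $c_{ij}=z\otimes(\xi_i,\xi_j)$ for some $z$ and $\xi_1,\xi_2,\xi_3$;
\item[(ii)] the three cycles have the same two ends.
\end{itemize}
Assume that $\Xi$ has at least three elements. By minimality, no end can disappear in a limit along $H$, and no two ends can merge. Hence there is $R$ such that for all $y\in H_x$:
\begin{itemize}
\item[(a)] all medians of triples from $\Xi$, in the fibre through $\phi(y)$, are within $R$ of $\phi(y)$;
\item[(b)] each $\xi\in\Xi$ occurs in some $c_{ij}$ over a simplex within $R$ of $p\phi(y)$.
\end{itemize}
By (a), $\phi|_{H_x}$ is close to the composite of $p\phi$ with a section. So $p\phi|_{H_x}$ is a coarse embedding, and $z=(p\phi)_*[H_x]$ is a non-zero top cycle of $K$.

By (a) and (b), the ray from $\phi(y)$ to $\xi\in\Xi$ in its fibre stays near $\phi(\Pi_1\cup\Pi_2\cup\Pi_3)$. As $p\phi|_{H_x}$ is a coarse embedding, it leaves any given neighbourhood of $\phi(H_x)$ for good after a time independent of $y$. So it stays near a single $\phi(\Pi_i)$, with a bound independent of $y$. The index $i$ depends only on $\xi$, since all these rays are at finite Hausdorff distance.

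If two ends $\xi\neq\xi'$ had the same index $i$, then $z\otimes(\xi,\xi')$ would be a non-zero top cycle supported near the image of the half-space $\Pi_i$. This contradicts Lemma \ref{cycles}. So $\Xi=\{\xi_1,\xi_2,\xi_3\}$, with $\xi_i$ of index $i$. Then $c_{ij}$ has only the ends $\xi_i$ and $\xi_j$, and $c_{12}+c_{13}+c_{23}=0$ gives (i).

Both (i) and (ii) persist in limits along $H$. Fix $\eta^-\neq\eta^+$ and a dense sequence of further ends $\eta_k$. By compactness there is a limit in which each triple $\eta^-,\eta^+,\eta_k$ satisfies (i) or (ii). By Lemma \ref{tangent}, no end is tangent to $H_x$ in case (i), while two are in case (ii). So the same case holds for all $k$.

In case (i) we get $c(\eta^-,\eta_k)=z\otimes(\xi^-,\xi_k)$. Here $z$ and $\xi^-$ do not depend on $k$, since $\xi^-$ is the only end of $c(\eta^-,\eta^+)$ tangent to the half-flat on the side of $\eta^-$. By continuity and additivity $T\times H$ is vertical. In case (ii) it is horizontal, for the same reasons.
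\end{proof}

Now let $Y$ have $r\in\{1,2\}$ tree factors $T_i$, and fix an end $\eta_i^-$ of each. For $\eta=(\eta_i)$ with $\eta_i\neq\eta_i^-$, let $c(\eta)$ be the cycle of the flat given by the lines $(\eta_i^-,\eta_i)$. If a clopen set contains exactly one end of $c(\eta)$, then it contains an end of $c(\eta')$ for all $\eta'$ near $\eta$. So the number of ends is lower semicontinuous. As it is bounded, it is locally constant on a dense open set. We call the points of this set {\em stable}.

\begin{lem}\label{stable}
Let $\eta$ be stable, and let $\xi$ be an end of $c(\eta)$ whose $T_i$-coordinate tends to $\eta_i$ for each $i$. Then $\phi$ has a limit in which, for suitable new ends $\eta_i^-$,
$$c(\eta')=z_\xi\otimes(\xi^-,\xi(\eta'))\qquad\text{for all }\eta'.$$
Here $z_\xi$ is the coefficient of $\xi$ in the original cycle $c(\eta)$. The limit is normalised by elements $g_m\in F$ such that $g_m^{-1}o$ tends to $\xi$ near a ray. Each $\xi(\eta')$ is a limit of points $g_m\xi_m$, where $\xi_m\to\xi$ is an end of an original cycle $c(\eta_m)$ with $\eta_m\to\eta$.
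\end{lem}

\begin{proof}
Let $U$ be a clopen set which separates $\xi$ from the other ends of $c(\eta)$. By stability, $c(\eta'')$ has exactly one end in $U$ for $\eta''$ near $\eta$. This end tends to $\xi$ and its coefficient tends to $z_\xi$, as $\eta''\to\eta$.

Take translations $s_m$ which send the base point to the coordinates of points going out along a ray to $\xi$ in $c(\eta)$. Since $F$ acts cocompactly on the fibre, we can normalise by elements $g_m\in F$, and these act trivially on $K$. They contract $\partial F\smallsetminus U$ to a single point $\xi^-$. Let the new ends be $\lim s_m^{-1}\eta_i^-$. If the components of $\eta'$ differ from these, then $\eta_m=s_m\eta'$ tends to $\eta$. The formula follows.
\end{proof}

\begin{cor}\label{getvertical}
If the cycle of some flat in $T\times H$ has an end which is not tangent to $H_x$, then $\phi$ has a vertical limit.
\end{cor}

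\begin{proof}
By Lemma \ref{tangent} we may write the cycle as $c(\eta)$, such that the $T$-coordinate of the given end $\xi$ tends to $\eta$. A clopen set $U$ which separates $\xi$ from the other ends of $c(\eta)$ contains no end tangent to the half-flat on the side of $\eta^-$. For stable $\eta'$ near $\eta$ the cycle $c(\eta')$ has an end in $U$, whose coordinate must therefore tend to $\eta'$. Now apply Lemma \ref{stable}.
\end{proof}

\section{Rigid Cantor sets and their stabilisers}\label{sec-rigid}

\begin{prop}\label{rigid}
Let $T$ be the Cayley tree of a non-abelian free group of finite rank, with base vertex $x_0$. Let $\Sigma$ be a family of simplices of $K$, and let $\iota_\sigma:T\to T_\sigma$, for $\sigma\in\Sigma$, be $(L,L)$-quasi-isometric embeddings with a common boundary map $\xi$. Let $A\leq F$ be the largest subgroup which is bounded on $\{\iota_\sigma(x_0)\mid\sigma\in\Sigma\}$.

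Then $A$ is finitely generated, and $\xi(\partial T)\subset\partial A$. For given $T$, $\Sigma$ and $L$ there are only finitely many possibilities for the conjugacy class of $A$.
\end{prop}

\begin{proof}
Write $\iota_\sigma(x_0)\approx g_\sigma o$. If $A_0\leq A$ is finitely generated, then the $g_\sigma^{-1}$ fall into finitely many classes according to their restriction to $A_0$. The elements on which any two automorphisms of the same class agree form a subgroup between $A_0$ and $A$. It has rank at most $N$, by (F2). So $A$ is finitely generated, by (F1).

Put $V=\xi(\partial T)$, and call the image of the set of ends of a half-tree of $T$ a {\em cone}. We show that every cone $W_0$ contains a cone $W\subset\partial D$, where $D\leq A$ is non-abelian and its core graph, with respect to a fixed $\sigma_1\in\Sigma$, has uniformly bounded size. This suffices: it shows that $\partial A\cap V$ is dense in $V$, and $D$ determines $A$ by Lemma \ref{bounded}.

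Suppose that a cone $W$ lies in $\partial D$, with $\rk D\leq N$. The convex hull of $W$ in $T_{\sigma_1}$ has no long segments without branch points. So it runs only over those natural edges of the core graph of $D$ which have uniformly bounded length. Hence $W\subset\partial D'$ for a free factor $D'$ of $D$ whose core graph has uniformly bounded size. Such subgroups form finitely many conjugacy classes, so they admit no infinite descending chain. We can thus choose $W\subset W_0$ and $D$ of bounded size, with $W\subset\partial D$, such that no proper subgroup of $D$ of rank at most $N$ has a subcone of $W$ in its limit set.

Let $\lambda_\sigma$ be the minimum, over the points of $T_\sigma$, of the largest displacement of a generator of $D$. Suppose that $\lambda_\sigma$ is bounded. By Lemma \ref{bounded}, the minimising points are at bounded distance from the medians of a fixed triple in $W$, and hence from the $\iota_\sigma(x_0)$. So $D\leq A$, as desired.

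Suppose that $\lambda_{\sigma_k}\to\infty$. After rescaling and passing to a subsequence, the minimal $D$-subtrees $S_k\subset T_{\sigma_k}$ converge to a very small $D$-tree $S$ in the boundary of the Outer space of $D$. Let $R$ be a free simplicial $D$-tree and $j:R\to S$ an equivariant map. Let $v(j)$ be the sum of the lengths of the images of the edges of $R/D$. We can approximate $j$ by equivariant maps $j_k:R\to S_k$. By bounded cancellation (\cite{GJLL}, Lemma 3.1), $j_k$ sends the median of three ends to within $v(j_k)$ of their median in $S_k$. For two given triples in $W$, the distance of their medians in $S_k$ tends to $0$, by hypothesis. Therefore
\begin{equation}\label{small}
\text{the medians of triples in $W$ have a $j$-image of diameter }\leq 2v(j).
\end{equation}
These medians are coarsely dense along each ray to a point of $W$.

If $S$ does not have dense orbits, it collapses to a one-edge splitting of $D$ over a trivial or cyclic group \cite{Le}. By (\ref{small}), rays to points of $W$ have bounded image in its Bass--Serre tree. So each point of $W$ is in the limit set of a vertex stabiliser. By Baire's theorem one of these limit sets contains a subcone of $W$.

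If $S$ has dense orbits, then $v(j)$ can be made arbitrarily small. Levitt and Lustig (\cite{LL}, sections 2 and 3) associate to each end $\zeta$ with bounded image a point $\mathcal Q(\zeta)$ in the completion of $S$, such that for every $j$ the image of a ray to $\zeta$ eventually stays within $2v(j)$ of $\mathcal Q(\zeta)$. By (\ref{small}), $\mathcal Q$ is constant on $W$. By the index theorem of Coulbois and Hilion \cite{CH}, a fibre $\mathcal Q^{-1}(P)$ consists of the limit set of $\mathrm{Stab}(P)$ and of at most countably many other points. As $W$ is a Cantor set, it lies in that limit set.

In both cases a subcone of $W$ lies in the limit set of a point stabiliser. This is a proper subgroup of $D$ of rank at most $\rk D$ \cite{GaL}, contrary to the choice of $D$.
\end{proof}

\begin{prop}\label{top}
Let $A_1\leq A\leq F$ be finitely generated and non-abelian. Suppose that a bounded neighbourhood of $C(A)\sigma_0$ supports a non-zero top cycle of $K$. Then $C(A)$ has finite index in $C(A_1)$.
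\end{prop}

\begin{proof}
We have $\dim C(A)\geq d$. Otherwise the cycle, pulled back to the universal cover of the classifying space in (F4), would bound a locally finite chain. It would then bound in $K$, and be zero.

We next show that $A$ lies in a subgroup $\hat A$ of rank two such that $C(\hat A)$ has finite index in $C(A)$. Let $F'$ be the smallest free factor containing $A$, let $k$ be its rank, and let $C'$ be the pointwise stabiliser of $A$ in $\Aut(F')$. Then $C(A)$ is an extension of $C'$ by $C(F')$. Since $G$ contains $C(F')\rtimes\Aut(F')$, (F5) gives $\dim C(F')\leq 2(N-k)$. Hence $\dim C'\geq 2k-3$.

We use the canonical JSJ decomposition of $F'$ relative to $A$ (\cite{GL1}, section 4). It is a bipartite graph of groups with infinite cyclic edge groups. The vertex groups of one kind are cyclic. Those of the other kind are non-abelian, and they are rigid or come from surfaces $S$. The group $A$ lies in a rigid vertex group $\hat A$. A finite index subgroup of $C'$ fixes $\hat A$ pointwise and maps to the product of the pure mapping class groups $\mathrm{PMod}(S)$. The kernel is an abelian group of Dehn twists, whose rank is at most the number of edges minus the number of cyclic vertices.

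Let $b$ be the first Betti number of the graph and $\nu$ the number of rigid vertices. Then
$$\dim C'\ \leq\ b-1+\nu+\sum_S\big(1+\dim\mathrm{PMod}(S)\big).$$
Let $h_S$ be the first mod $2$ Betti number of the closed surface obtained by capping $S$, and put $h'_S=\max(h_S-1,0)$. The formulas of Harer and Ivanov \cite{Har,Iv} give $1+\dim \mathrm{PMod}(S)\leq|\chi(S)|+h'_S$. Mod $2$ homology gives $b+\sum h_S\leq k$, and $b<k$ since the vertex groups are non-trivial. So $b+\sum h'_S\leq k-1$. The Euler characteristic gives $\nu+\sum|\chi(S)|\leq k-1-(\rk\hat A-2)$. Altogether
$$\dim C'\leq 2k-3-(\rk\hat A-2),$$
and so $\rk\hat A=2$.

As $A_1$ is non-abelian, it lies in no proper free factor of $\hat A$. By (F1), a finite index subgroup of $C(A_1)$ preserves $\hat A$. If its image in $\Aut(\hat A)$ were infinite, it would contain a subgroup $C(\hat A)\rtimes\Z$. This group has dimension at least $d+1$ and embeds in $\Out(F)$, which is impossible.
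\end{proof}

\section{Commuting branchings}\label{sec-cross}

Let $\phi:T_1\times T_2\times L\to E$ be a coarse embedding, with $L=\R^{d-1}$. We call a pair of lines $\ell_i\subset T_i$ {\em crossed} if both $T_1\times(\ell_2\times L)$ and $T_2\times(\ell_1\times L)$ are vertical.

\begin{prop}\label{cross}
There are no crossed pairs.
\end{prop}

\begin{proof}
Suppose that $\ell_i=(\eta_i^-,\eta_i^+)$ form a crossed pair. The two vertical products have a flat in common, so they have the same base $z$. Let $\alpha:\partial T_1\to\partial F$ and $\beta:\partial T_2\to\partial F$ be their maps on ends. We label the ends so that $\alpha(\eta_1^\pm)=\beta(\eta_2^\pm)=\xi^\pm$, and put $\lambda=(\xi^-,\xi^+)$.

\smallskip\noindent
{\em Step 1: $\lambda$ is the axis of an element of $F$.}
By Lemma \ref{vertical} and Proposition \ref{rigid} there are finitely generated subgroups $A$ and $B$ with $\alpha(\partial T_1)\subset\partial A$ and $\beta(\partial T_2)\subset\partial B$. They are bounded on $\phi(\{x\}\times\ell_2\times L)$ and on $\phi(\ell_1\times\{y\}\times L)$ respectively. These two sets are coarse sections over $|z|$, and they are at infinite Hausdorff distance. By Lemma \ref{bounded}, $A\cap B$ is abelian. So it is infinite cyclic, with axis $\lambda$. Note that this step applies to every crossed pair, for every coarse embedding.

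\smallskip\noindent
{\em Step 2: the cycle of a stable flat.}
Let $\eta=(\eta_1,\eta_2)$ be stable, with $\eta_i\neq\eta_i^\pm$. We claim that no end of $c(\eta)$ has coordinates tending to both $\eta_1$ and $\eta_2$. Otherwise Lemma \ref{stable} gives a limit in which every $\eta'$ defines a crossed pair. By Step 1 all the lines $(\xi^-,\xi(\eta'))$ of that limit would be axes. But they are distinct, and distinct axes have no common end.

By Lemma \ref{tangent}, each end of $c(\eta)$ is therefore an end of
$$c(\eta_1,\eta_2^+)=z\otimes(\xi^-,\alpha(\eta_1))\quad\text{or of}\quad c(\eta_1^+,\eta_2)=z\otimes(\xi^-,\beta(\eta_2)).$$
The coordinates of $\xi^-$ tend to $\eta_1^-$ and $\eta_2^-$, and far out in that quadrant $c(\eta)$ agrees with $z\otimes\lambda$. Hence
\begin{equation}\label{bent}
c(\eta)=z\otimes\xi^-+z_\alpha\otimes\alpha(\eta_1)+z_\beta\otimes\beta(\eta_2),\qquad z_\alpha+z_\beta=z .
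\end{equation}
A formula of this form holds for all nearby points, as they are stable too.

From now on we fix $\eta$, write $\alpha=\alpha(\eta_1)$ and $\beta=\beta(\eta_2)$, and allow constants to depend on $\eta$. Let $\Omega$ be the set of $d$-simplices in $z_\alpha$ but not in $z$. They also belong to $z_\beta$. Over $\sigma\in\Omega$ the cycle $c(\eta)$ is the single line $\Lambda_\sigma=(\alpha,\beta)$. Over a simplex of $z$ it is a line of $c(\eta_1,\eta_2^+)$ or of $c(\eta_1^+,\eta_2)$.

The set $\Omega$ contains simplices arbitrarily far from $|z|$. Otherwise $|c(\eta)|$ would lie near the union of the last two cycles, whereas the quadrant pointing to $(\eta_1,\eta_2)$ does not lie near the two corresponding flats.

\smallskip\noindent
{\em Step 3: $A$ and $B$ have bounded geometry over $\Omega$.}
Apply Lemma \ref{stable} to the end $\alpha$ and to the product of $T_1$ with $(\eta_2^-,\eta_2)\times L$. We obtain a vertical limit with base $z_\alpha$. By (\ref{bent}) its ends are limits of points of the sets $g_m\partial A$. The convex hulls of these sets meet a fixed ball, so there are only finitely many of them. Hence the ends lie in one translate of $\partial A$.

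By Proposition \ref{rigid}, some non-abelian subgroup $A_1\leq A$ is therefore bounded on a section over $z_\alpha$. Since $|z|$ lies near $C(A)\sigma_0$, Proposition \ref{top} and Lemma \ref{bounded} show that $A$ is bounded on the same section. Likewise $B$ is bounded on a section over $z_\beta$.

Let $\sigma\in\Omega$. The minimal subtrees of $A$ and $B$ in $T_\sigma$ have quotients of bounded size, and both contain $\lambda$. Their intersection lies uniformly close to $\lambda$. Indeed, a long common segment leading away from $\lambda$ would contain two vertices in the same $A$-orbit and in the same $B$-orbit. They would differ by an element of $A\cap B$, which preserves the distance to $\lambda$. It follows that the point $r_\sigma=m_\sigma(\xi^-,\alpha,\beta)$ of $\Lambda_\sigma$ is uniformly close to $\lambda$.

Let $x_i$ be an arclength coordinate on $(\eta_i^-,\eta_i)$, increasing towards $\eta_i$. Let $\eta_1^R$ branch off this line at $x_1=R$, and put $\alpha^R=\alpha(\eta_1^R)$ and $q_\sigma^R=m_\sigma(\xi^-,\alpha,\alpha^R)$. By Lemma \ref{bounded}, distances between medians of points of $\partial A$ are uniformly comparable in $T_\sigma$ and in the fibres over $z$. So there are $\epsilon>0$ and $R_0$ such that, for $R\geq R_0$ and $\sigma\in\Omega$, the point $q^R_\sigma$ lies on $[r_\sigma,\alpha)$ at distance at least $\epsilon R$ from $r_\sigma$. The lines $\Lambda_\sigma$ and $(\alpha^R,\beta)$ then share exactly the ray $[q_\sigma^R,\beta)$.

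\smallskip\noindent
{\em Step 4: the coordinates are constant around $r_\sigma$.}
Enlarge $R_0$ so that (\ref{bent}) applies to $c'=c(\eta_1^R,\eta_2)$ for $R\geq R_0$. For a suitable $C$, which we now fix, we claim:
\begin{equation}\label{dagger}
\text{if $x_1\leq R-C$ somewhere on $\Lambda_\sigma$, then $x_1\leq R+C$ on $[q_\sigma^R,\beta)$.}
\end{equation}
Indeed, $c(\eta)$ and $c'$ agree where $x_1\leq R-C$. So $c'$ is non-zero over $\sigma$, and by (\ref{bent}) it is the line $(\alpha^R,\beta)$ there. The ray $[q_\sigma^R,\beta)$ then lies in both cycles, which gives the claim.

Let $X_i=X_i(\sigma)$ be the coordinate $x_i$ of $r_\sigma$, and assume $X_1,X_2\geq R_0+2C$. Taking $R=X_1-2C$ in (\ref{dagger}) shows that $x_1\geq X_1-3C$ on all of $\Lambda_\sigma$. Taking $R=X_1+C$ shows that $x_1\leq X_1+2C$ on $[r_\sigma,\beta)$, and on the initial segment of $[r_\sigma,\alpha)$ of length $\epsilon X_1$. The symmetric statements hold for $x_2$. Thus
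\begin{equation}\label{constant}
|x_1-X_1|\leq 3C\quad\text{and}\quad|x_2-X_2|\leq 3C\qquad\text{on } J_\sigma,
\end{equation}
where $J_\sigma\subset\Lambda_\sigma$ extends from $r_\sigma$ for a distance $\epsilon X_1$ towards $\alpha$ and $\epsilon X_2$ towards $\beta$.

\smallskip\noindent
{\em Step 5: the contradiction.}
If $\sigma\in\Omega$ is far from $|z|$, then $X_1$ and $X_2$ are both large, since $p\phi$ maps the two vertical products near $|z|$. Fix such a simplex, and let $M$ be its value of $X_2$.

Suppose that $\sigma\in\Omega$ has $X_1$ large and $|X_2-M|\leq4C$. Move the point of the flat corresponding to $r_\sigma$ to the tree coordinates $(X_1+8C,M)$. Its image is close to a point $r'$ of $|c(\eta)|$ whose coordinates are within $C$ of these. As they are large, $r'$ lies on $\Lambda_{\sigma'}$ for some $\sigma'\in\Omega$. The distance from $r_\sigma$ to $r'$ is bounded independently of $M$ and $X_1$. Since $\sigma\mapsto r_\sigma$ is a section, so is the distance from $r'$ to $r_{\sigma'}$. Hence $r'\in J_{\sigma'}$, if the first simplex was chosen far enough from $|z|$. Now (\ref{constant}) gives
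$$X_1(\sigma')\geq X_1(\sigma)+4C\qquad\text{and}\qquad|X_2(\sigma')-M|\leq 4C .$$

Iterating, we find simplices with $X_1\to\infty$ and $X_2$ bounded. The segments $J_\sigma$ become arbitrarily long. By (\ref{constant}) each of them lies within a fixed distance of $\phi(\{x\}\times\ell_2\times L)$ for some $x\in T_1$. This contradicts Lemma \ref{vertical} (1).
\end{proof}

\section{Flats of Dehn twists and preservation of fibres}\label{sec-fibres}

For the rest of the paper $\Gamma$ is twist-full and $f:\Gamma\to G$ is a coarse embedding. Limits of $f$ are defined as before, using translations from $\Gamma$.

Let $a,x_1,\dots,x_{N-1}$ be a basis. Put $x_{-i}=x_i^{-1}$ and $I=\{0,\pm1,\dots,\pm(N-1)\}$. For $t\in\Z^I$, taken modulo constant vectors, define the Dehn twist
$$\theta_t:\qquad a\mapsto a,\qquad x_i\mapsto a^{t_i-t_0}\,x_i\,a^{t_0-t_{-i}} .$$
Varying only $t_0$ gives the powers of $\ad(a)$. Choose $q\geq1$ such that $\Gamma$ contains the $q$-th powers of the finitely many Nielsen twists used in this section. Then $\cA=\{\theta_t\mid t\in q\Z^I\}$ is a subgroup of $\Gamma$ isomorphic to $\Z^{d+1}$.

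For $j\neq0$ put $B_j=\langle a^q,\ x_ja^qx_j^{-1}\rangle$. For $k\notin\{0,\pm j\}$ let $B_j^k$ be the group of automorphisms $x_k\mapsto wx_k$ with $w\in B_j$, which fix the other basis elements. Let $B_j^0=\ad(B_j)$. The twist $\tau_j:x_j\mapsto x_ja^q$ fixes $B_j$ pointwise. So these groups generate a direct product
$$X_j=\prod_{k\neq\pm j}B_j^k\ \times\langle\tau_j\rangle\ \cong\ (F_2)^d\times\Z$$
in $\Gamma$. It contains $\cA$ as the product of $\langle\tau_j\rangle$ with one axis in each free factor. The coordinate along the axis in $B^k_j$ is proportional to $t_k-t_j$. Keeping the whole factor $B_j^k$ and only the axes of the others, we get a product $T\times H$ in $\Gamma$ which contains $\cA$ as a flat. We denote it by $[k,j]$.

\begin{lem}\label{direction}
Every end of $f_*[\cA]$ is tangent to the line $\langle\ad(a^q)\rangle$.
\end{lem}

\begin{proof}
Otherwise $t_i-t_j$ is unbounded along some end, for some $i,j\neq0$. As $N\geq3$, we can assume $i\neq\pm j$. By Corollary \ref{getvertical} we can replace $f$ by a limit in which $[i,j]$ is vertical. By Proposition \ref{regular} we can pass to further limits along $\cA$, until each $[k,l]$ is vertical or horizontal. These properties persist, since $\cA$ acts by translations on each of the products.

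Now $f_*[\cA]=z\otimes\lambda$, and $[k,l]$ is vertical exactly if $t_k-t_l$ is unbounded along $\lambda$. As $t_i-t_j$ is unbounded, so is $t_0-t_j$ or $t_0-t_i$. In the first case $[i,j]$ and $[0,j]$ give a crossed pair in $X_j$. In the second case $[j,i]$ and $[0,i]$ give one in $X_i$. Both contradict Proposition \ref{cross}.
\end{proof}

\begin{prop}\label{fibres}
The sets $pf(gF)$, for $g\in\Gamma$, have uniformly bounded diameter.
\end{prop}

\begin{proof}
Let $\cA_1=\cA,\cA_2,\dots,\cA_r$ be the groups defined as above for the given basis and for the bases obtained by replacing one $x_i$ by $x_ix_j$, where $i\neq\pm j$. If $\theta_t$ also belongs to the group of such a basis, then $t_{-i}=t_j$. So the intersection of the $\cA_k$ is $Z=\langle\ad(a^q)\rangle$. Consequently, for each $R$, the intersection of their $R$-neighbourhoods lies in a bounded neighbourhood of $Z$.

Apply Lemma \ref{direction} to the maps $x\mapsto f(gx)$. As at most two ends are tangent to $gZ$, we get
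$$f_*[g\cA_k]=z_k(g)\otimes\lambda(g),$$
where $\lambda(g)$ does not depend on $k$. Let $D_R(g)\subset K$ be the intersection of the $R$-neighbourhoods of the sets $|z_k(g)|$. For a uniform $R$, which we fix, it contains $pf(g)$.

If $\sigma\in D_R(g)$, then the line $\lambda(g)$ in $T_\sigma$ is uniformly close to each $f(g\cA_k)$, and hence to $f(gZ)$. Its two ends go to opposite ends of $f(gZ)$, so it passes uniformly close to every point of $f(gZ)$. Therefore both $D_R(g)$ and $pf(gZ)$ have uniformly bounded diameter.

It remains to show that $z_k(g\,\ad(w))=z_k(g)$ for all $w\in F$, since then $pf(gF)\subset D_R(g)$. It suffices to treat $k=1$ and a basis element $w$. We first check that $|z_1(g\,\ad(w))|$ lies in a bounded neighbourhood of $|z_1(g)|$. For $w=a$ this is clear, as $\ad(a)$ commutes with $\cA$. For $w=x_i$, let $H\leq\cA$ be given by $t_{-i}=t_0$. If $\theta\in H$, then $\theta(x_i)=a^mx_i$ with $m\in q\Z$, and
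$$\ad(x_i)\,\theta=\theta\,\ad(a^{-m})\,\ad(x_i).$$
So $\ad(x_i)H$ lies in a bounded neighbourhood of $\cA$. It meets every coset of $Z$ in $\ad(x_i)\cA$, and $pf$ is uniformly bounded on the cosets of $Z$. This gives the inclusion.

Thus the non-zero top cycle $z_1(g\,\ad(w))\otimes\lambda(g)$ is supported near $f(g\cA)$. By Lemma \ref{cycles} it equals $f_*[g\cA]$.
\end{proof}

\section{The boundary map and coarse superrigidity}\label{sec-boundary}

For $g\in G$ write $T_g$ for the fibre through $go$. By Proposition \ref{fibres}, $f$ induces uniform coarse embeddings $T_g\to T_{f(g)}$ for $g\in\Gamma$. They are uniform quasi-isometric embeddings, and they send $go$ close to $f(g)o$. Since $f(x)$ and $f(xs)$ are at bounded distance for each fixed $s\in\Gamma$, they all have the same boundary map $h:\partial F\to\partial F$.

Call a map of $\partial F$ {\em admissible} if it is the boundary map of uniform quasi-isometric embeddings $T_g\to T_{f(g)}$, for all $g\in\Gamma$. If $w,w'\in F$, then $w'hw$ is admissible. For an element $y$ of the fixed basis, let $A_y$ be the subgroup generated by the other basis elements. Fix two distinct basis elements $a$ and $b$.

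\subsection{Virtual equivariance}

\begin{lem}\label{unique}
Two admissible maps $h_1,h_2$ which agree on the four ends $b^{\pm\infty}$ and $ab^{\pm\infty}$ are equal.
\end{lem}

\begin{proof}
Let $U$ be the group of all $w\in A_a$ such that the twist $\delta_w:a\mapsto w^{-1}a$ lies in $\Gamma$. It contains a power of every primitive element of $A_a$, so it accumulates at every point of $\partial A_a$. The tree $T_{\delta_w}$ contains the Cayley tree of $A_a$, and an edge joins its vertex $w$ to the vertex $a$.

Fix $k\in\Z$, and consider those $w\in U$ which begin with $b^k$ followed by a letter other than $b^{\pm1}$. In $T_{\delta_w}$, the median of $b^{\pm\infty}$ and $ab^{\infty}$ is $b^k$, and the median of $ab^{\pm\infty}$ and $b^\infty$ is adjacent to $w$. So the two embeddings $T_{\delta_w}\to T_{f(\delta_w)}$ are uniformly close at $b^k$ and at $w$.

Apply Proposition \ref{rigid} to their restrictions to the Cayley tree of $A_a$, with base vertex $b^k$. Both give the same group $R$, and $\partial R$ contains both sets $h_i(\partial A_a)$. Let $\tau$ be a triple in $\partial A_a$ with median $1$. The medians of $h_1(w\tau)$ and $h_2(w\tau)$ are at bounded distance in $T_{f(\delta_w)}$, and hence, by Lemma \ref{bounded}, in the Cayley tree of $R$. Letting $w$ tend to an end and varying $k$, we get $h_1=h_2$ on $\partial A_a$.

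The same argument applies to any two basis elements and to any translate of the four ends. Suppose that $h_1=h_2$ on $g\partial A_y$, where $g\in F$. Let $g'\in gA_y$ and $y'\neq y$, and choose a third basis element $b'$. Then $g\partial A_y$ contains the ends $g'b'^{\pm\infty}$ and $g'y'b'^{\pm\infty}$. So $h_1=h_2$ on $g'\partial A_{y'}$. By induction the maps agree on all sets $g\partial A_y$, and the union of these is dense.
\end{proof}

\begin{lem}\label{equivariant}
There are a finite index subgroup $F^0\leq F$ and an injective homomorphism $\rho:F^0\to F$ with $hw=\rho(w)h$ for $w\in F^0$. There is a finite index subgroup $\Gamma^0\leq\Gamma$ such that for each $\Phi\in\Gamma^0$ some $\Psi\in G$ satisfies $h\Phi=\Psi h$.
\end{lem}

\begin{proof}
Consider the trees $T_{\delta_w}$ with $w=b^m\in U$. In them the group $A_a$ is bounded on the vertices $1$, and $\langle b,aba^{-1}\rangle$ is bounded on the vertices $b^m$. For $g\in F$, Proposition \ref{rigid} gives groups $R_g$ and $R_g'$ whose limit sets contain the $hg$-images of the limit sets of these two groups. They are bounded on sections whose distance tends to infinity with $m$. So $R_g\cap R_g'$ is cyclic, with ends $hg(b^{\pm\infty})$.

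The groups $R_g$ and $R_g'$ belong to finitely many conjugacy classes. Their minimal subtrees in $T_{f(1)}$ pass uniformly close to the image of the vertex $g$, and so do those of $R_{ga}$ and $R'_{ga}$. Hence the ordered quadruples $hg(b^{\pm\infty})$, $hg(ab^{\pm\infty})$, for $g\in F$, fall into finitely many $F$-orbits. By Lemma \ref{unique} the same is true for the maps $hg$. So the subgroup $F^0$ of all $w$ with $hw\in Fh$ has finite index, and this relation defines $\rho$.

For $\Phi\in\Gamma$, the map $f(\Phi)^{-1}h\Phi$ is the boundary map of a uniform quasi-isometric embedding of $T_{\sigma_0}$ into itself which moves $o$ a bounded distance. It is equivariant for a homomorphism $\Phi^{-1}(F^0)\to F$, and is determined by it. There are finitely many subgroups $\Phi^{-1}(F^0)$, and the values on their generators are bounded. So there are finitely many such maps, which gives the second claim.
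\end{proof}

\subsection{Surjectivity}

\begin{lem}\label{noperiodic}
Let $J\leq F$ be non-trivial, finitely generated and of infinite index. Then the sets $\Phi(\partial J)$, for $\Phi\in\Gamma$, fall into infinitely many $F$-orbits.
\end{lem}

\begin{proof}
Suppose that $\partial J_1,\dots,\partial J_r$ represent the orbits, where the $J_i$ are images of $J$. Let $\delta$ be the Nielsen twist $b\mapsto ab$. Its cyclic splitting has the vertex group $W=\langle A_b,\ b^{-1}ab\rangle$, of infinite index. Let $\psi$ be atoroidal and fully irreducible, and let $1\neq w\in J$. By (F3), for large $m$ the element $\psi^{-m}(w)$ is not conjugate into $W$, and no non-trivial power of $\psi^m(a)$ is conjugate into any $J_i$.

Under iteration of $\delta$, the cyclic word of $\psi^{-m}(w)$ acquires arbitrarily long powers of $a$ as subwords \cite{CL}. A power of $\psi^m\delta\psi^{-m}$ lies in $\Gamma$. Applying its iterates to $w$, we see that the core graph of some $J_i$ carries arbitrarily long segments of the axis of $\psi^m(a)$. So it carries a power of $\psi^m(a)$, a contradiction.
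\end{proof}

\begin{prop}\label{onto}
The map $h$ is a homeomorphism of $\partial F$.
\end{prop}

\begin{proof}
The image $V$ of $h$ is the limit set of $\rho(F^0)$. Its stabiliser $P$ in $F$ contains $\rho(F^0)$ with finite index. The automorphisms $\Psi$ of Lemma \ref{equivariant} preserve $V$, and hence $P$. As $\Psi|_P$ is determined by its action on $V$, we get an injective homomorphism $\Gamma^0\to\Aut(P)$. By Lemma \ref{noperiodic}, no non-trivial finitely generated subgroup of infinite index in $P$ has a conjugacy class with finite $\Gamma^0$-orbit.

The non-trivial intersections $P\cap wPw^{-1}$, for $w\notin P$, are finitely generated and of infinite index in $P$. They form finitely many conjugacy classes of $P$, which are permuted by $\Gamma^0$. So there are none, and $P$ is malnormal.

We now use a theorem of Guirardel and Levitt \cite{GL1} on a finitely generated malnormal subgroup $P$. If the group of outer automorphisms of $P$ which extend to $F$ is infinite, then $P$ is a vertex group of a splitting of $F$, and a finite index subgroup of this group acts by conjugation on each incident edge group. In our case the group is infinite and the incident edge groups are trivial, because no non-trivial conjugacy class of $P$ has a finite orbit. So $P$ is a free factor. Since $\Aut(P)$ contains $\Gamma^0$, it contains $\Z^{2N-2}$. By (F5) this forces $P=F$.
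\end{proof}

\subsection{Proof of the main results}

\begin{lem}\label{inner}
Let $u$ be a homeomorphism of $\partial F$ which is the boundary map of uniform quasi-isometries $T_g\to T_g$, for all $g\in\Gamma$. Then $u\in F$.
\end{lem}

\begin{proof}
Take any basis, let $x$ be one of its elements, and let $A$ be generated by the others.

\smallskip\noindent
(1) We show that $u$ permutes the sets $g\partial A$, for $g\in F$. Put $W=u(g\partial A)$. Suppose that its convex hull in the Cayley tree contains an $x$-edge. After translating, this is the edge from $1$ to $x$. Choose $\xi_1,\xi_2\in W$ on the side of $1$ and $\xi_3,\xi_4\in W$ on the side of $x$. For $i=1,2$, either $\xi_i\in\partial A$, or $\xi_i$ begins with $w_ix^{-1}$, or it begins with $w_ix$ and $w_i\neq1$, where $w_i\in A$. Choose a primitive $c\in A$ such that $c^{-\infty}$ is different from the $\xi_i$ and is not fixed by a non-trivial $w_i$.

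Let $S_m$ be the Cayley tree of the basis in which $x$ is replaced by $c^mx$. For $m$ in an infinite subgroup of $\Z$ the trees $S_m$ are at bounded distance from trees $T_{g'}$ with $g'\in\Gamma$. So $u$ is a uniform quasi-isometry on them. Distances between medians of points of $g\partial A$ do not depend on $m$, hence those for $W$ are bounded.

On the other hand, in $S_m$ the rays to $\xi_3$ and $\xi_4$ leave the subtree of $A$ at $c^{-m}$. The rays to $\xi_1$ and $\xi_2$ stay in it, or leave it at $w_i$ or $w_ic^{-m}$. By the choice of $c$, the distance between the lines $(\xi_1,\xi_2)$ and $(\xi_3,\xi_4)$ tends to infinity with $m$. This contradiction shows that $W$ lies in one translate of $\partial A$. The same holds for $u^{-1}$, and (1) follows.

\smallskip\noindent
(2) For each basis element other than $x$, take a translate of the limit set of the free factor which omits it. The non-empty intersections of such families are exactly the pairs $\{gx^{\pm\infty}\}$. So $u$ permutes the axes of the conjugates of $x$. This holds for every primitive element $x$.

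\smallskip\noindent
(3) A partition of $\partial F$ into two clopen sets which splits no $g\partial A$ is given by a $2$-colouring of the cosets $gA$, such that only finitely many $x$-edges join different colours. Let $m$ be the number of these edges. For $w\in A$, each $x$-edge lies on exactly one axis of a conjugate of $xw$, and for all but finitely many $w$ no such axis contains two of the $m$ edges. So the partition separates the ends of exactly $m$ of these axes, for almost all $w$. By (1) and (2), $u$ therefore permutes the partitions defined by single $x$-edges.

This holds for each basis element. Hence $u$ is induced by an automorphism of the Cayley tree which preserves the unoriented labels of the edges. For distinct basis elements $x,y,y'$, the axes of the conjugates of $xyy'$ pass between $x$-edges and $y$-edges only through the turn $\{x^{-1},y\}$. By (2) this turn is preserved. So the orientations are preserved too, and $u\in F$.
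\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{onto} the embeddings $T_g\to T_{f(g)}$ are uniform quasi-isometries. So Lemma \ref{inner} applies to $h^{-1}wh$ for every $w\in F$. Thus $h^{-1}Fh$ is a subgroup of $F$. It has rank $N$, and it has finite index as it contains $F^0$. Hence it equals $F$. Conjugation by $h$ is then an automorphism of $F$, and $h$ is its boundary map, since both agree on attracting fixed points.

After composing $f$ with a left translation we can assume that $h$ is the identity. This does not change the uniform constants. For $g\in\Gamma$ we now have a uniform quasi-isometry $T_g\to T_{f(g)}$ which is the identity on $\partial F$ and sends $go$ close to $f(g)o$. It respects medians, so it is coarsely $F$-equivariant. The $g$-images of the basis elements have displacement $1$ at $go$, and hence uniformly bounded displacement at $f(g)o$. So $f(g)^{-1}g$ belongs to a finite set, which depends only on $\Gamma$ and the control functions.

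Finally, if the translation by $g$ is at bounded distance from the identity on $\Gamma$, then $g$ commutes with a finite index subgroup of $\Inn(F)$. So $g=1$, which gives uniqueness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
(1) If $\Gamma$ embeds coarsely into $\Gamma'$, then by Theorem \ref{main} some $g\Gamma$ lies in finitely many cosets $\Gamma's$. So $\Gamma\cap g^{-1}\Gamma'g$ has finite index in $\Gamma$. The converse is clear.

(2) Let $\pi$ be the homomorphism. After conjugating it, the elements $\pi(x)^{-1}x$ form a finite set. So $\pi$ is the identity on a normal subgroup of finite index. Each $\pi(x)^{-1}x$ centralises this subgroup, and is therefore trivial.

(3) The composite $G\to\Lambda\to G$ is close to a translation. So $\Lambda\to G$ is coarsely onto, and is a coarse equivalence. It conjugates the left translations of $\Lambda$ to coarse embeddings of $G$ with common control functions. By Theorem \ref{main} each of these is uniformly close to a unique translation, and this defines a homomorphism $\Lambda\to G$. It has finite kernel and image of finite index, because the action of $\Lambda$ on itself is proper and cobounded.
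\end{proof}

\begin{rem}
The hypothesis $N\geq3$ is needed: $\Aut(F_2)$ is commensurable with the mapping class group of the five-punctured sphere, and has commensurations which do not preserve $\Inn(F_2)$ (see \cite{BW}). Our proof uses the fibration of the target throughout. It does not apply to coarse embeddings into $\Out(\FN)$, and we do not know whether the analogue of Theorem \ref{main} holds for them.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BKMM} J. Behrstock, B. Kleiner, Y. Minsky, L. Mosher, {\em Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

\bibitem{BFH} M. Bestvina, M. Feighn, M. Handel, {\em Laminations, trees, and irreducible automorphisms of free groups}, Geom. Funct. Anal. 7 (1997).

\bibitem{Bi} R. Bieri, {\em Homological dimension of discrete groups}, Queen Mary College Mathematics Notes, 1976.

\bibitem{Bo} B. Bowditch, {\em Large-scale rigidity properties of the mapping class groups}, Pacific J. Math. 293 (2018).

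\bibitem{BW} M. Bridson, R. Wade, {\em Commensurations of $\Aut(F_N)$ and its Torelli subgroup}, Geom. Funct. Anal. 34 (2024).

\bibitem{CL} M. Cohen, M. Lustig, {\em Very small group actions on $\R$-trees and Dehn twist automorphisms}, Topology 34 (1995).

\bibitem{CH} T. Coulbois, A. Hilion, {\em Rips induction: index of the dual lamination of an $\R$-tree}, Groups Geom. Dyn. 8 (2014), arXiv:1002.0972.

\bibitem{Co} R. Coulon, {\em Outer automorphism groups of free Burnside groups}, Comment. Math. Helv. 88 (2013).

\bibitem{CV} M. Culler, K. Vogtmann, {\em Moduli of graphs and automorphisms of free groups}, Invent. Math. 84 (1986).

\bibitem{DV} W. Dicks, E. Ventura, {\em The group fixed by a family of injective endomorphisms of a free group}, Contemp. Math. 195 (1996).

\bibitem{FH} B. Farb, M. Handel, {\em Commensurations of $\Out(F_n)$}, Publ. Math. IH\'ES 105 (2007).

\bibitem{FM} B. Farb, L. Mosher, {\em The geometry of surface-by-free groups}, Geom. Funct. Anal. 12 (2002).

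\bibitem{GJLL} D. Gaboriau, A. Jaeger, G. Levitt, M. Lustig, {\em An index for counting fixed points of automorphisms of free groups}, Duke Math. J. 93 (1998).

\bibitem{GaL} D. Gaboriau, G. Levitt, {\em The rank of actions on $\R$-trees}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995).

\bibitem{GH} V. Guirardel, C. Horbez, {\em Measure equivalence rigidity of $\Out(F_N)$}, arXiv:2103.03696.

\bibitem{GL1} V. Guirardel, G. Levitt, {\em Splittings and automorphisms of relatively hyperbolic groups}, Groups Geom. Dyn. 9 (2015), arXiv:1212.1434.

\bibitem{GL2} V. Guirardel, G. Levitt, {\em McCool groups of toral relatively hyperbolic groups and stabilizers of automorphisms}, Algebr. Geom. Topol. 15 (2015).

\bibitem{Ham} U. Hamenst\"adt, {\em Geometry of the mapping class groups III: quasi-isometric rigidity}, arXiv:math/0512429.

\bibitem{Har} J. Harer, {\em The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986).

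\bibitem{HW} C. Horbez, R. Wade, {\em Commensurations of subgroups of $\Out(F_N)$}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{Iv} N. Ivanov, {\em Complexes of curves and the Teichm\"uller modular group}, Russian Math. Surveys 42 (1987).

\bibitem{Le} G. Levitt, {\em Graphs of actions on $\R$-trees}, Comment. Math. Helv. 69 (1994).

\bibitem{LL} G. Levitt, M. Lustig, {\em Irreducible automorphisms of $F_n$ have north-south dynamics on compactified outer space}, J. Inst. Math. Jussieu 2 (2003).

\bibitem{LY} M. Lustig, K. Ye, {\em Normal form and parabolic dynamics for quadratically growing automorphisms of free groups}, arXiv:1705.04110.

\bibitem{Mo} L. Mosher, {\em Homology and dynamics in quasi-isometric rigidity of once-punctured mapping class groups}, arXiv:math/0308065.

\bibitem{Ta} M. Takahasi, {\em Note on chain conditions in free groups}, Osaka Math. J. 3 (1951).

\end{thebibliography}

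\end{document}
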